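\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\id}{{\rm id}}
\newcommand{\Lin}{{\rm Lin}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Orbit equivalence types of analytic circle diffeomorphisms]
{Orbit equivalence types of real analytic circle diffeomorphisms
with a given rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 37E10, secondary 37A20, 37E20.}
\keywords{circle diffeomorphism, rotation number, Brjuno number,
orbit equivalence, odometer, renormalization}

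\begin{abstract}
Let $\alpha$ be irrational and let $\OO$ be an odometer of product type which is not of type ${\rm II}_1$. We determine the closure, in the analytic topology, of the set of real analytic circle diffeomorphisms with rotation number $\alpha$ which are orbit equivalent to $\OO$. It is the whole space if $\alpha$ is not a Brjuno number, and the set of non linearizable diffeomorphisms otherwise. These diffeomorphisms exist exactly when $\alpha$ fails Yoccoz's condition $\HH$, and they are then $C^\infty$-dense. We also show that the linearizable diffeomorphisms are dense in the analytic topology for every $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

A bimeasurable bijection of a nonatomic Lebesgue space $(X,\mu)$ is {\em nonsingular} if it preserves the class of null sets. Two such maps are {\em orbit equivalent} if a nonsingular isomorphism carries almost every orbit of one onto an orbit of the other. An ergodic one is of type ${\rm II}_1$, ${\rm II}_\infty$ or III according as it preserves a finite measure, an infinite $\sigma$-finite measure, or no $\sigma$-finite measure equivalent to $\mu$.

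Let $\nu_i$ ($i\geq1$) be positive probability vectors on finite sets $A_i$, with $\prod\nu_i$ nonatomic. The adding machine on $(\prod A_i,\prod\nu_i)$ is called an {\em odometer of product type}. Up to a null set, two points lie on one orbit if and only if they differ in finitely many coordinates. These odometers represent the two types II, every type ${\rm III}_\lambda$, the type ${\rm III}_\infty$ (often written ${\rm III}_1$), and uncountably many classes of type ${\rm III}_0$.

For irrational $\alpha$, let $F_\alpha$ be the space of orientation preserving $C^\infty$ diffeomorphisms of $S^1=\R/\Z$ with rotation number $\alpha$. Its elements are ergodic for the Lebesgue measure $m$, and each is orbit equivalent to an odometer of product type (\cite{Ka}; see also \cite{HW}). If $\alpha$ is Diophantine, they are all of type ${\rm II}_1$ \cite{Y1}. If $\alpha$ is Liouville, Hawkins and Schmidt \cite{HS} found an element of type ${\rm III}_\infty$, and Matsumoto \cite{M} proved that each of the types listed above is $C^\infty$-dense in $F_\alpha$. Kunde \cite{Ku} extended this to the class of every odometer of product type, which completed the $C^\infty$ picture. The examples of \cite{M,Ku} come from fast approximation by conjugation, which gives no control in the complex domain.

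In this paper we treat the subspace $F^\omega_\alpha$ of real analytic diffeomorphisms. A sequence {\em converges analytically} if suitable lifts extend to a common strip around $\R$ and converge uniformly there. Unless the $C^\infty$ topology is mentioned, the closure of a set means the set of its analytic limits. Let $\Lin_\alpha\subset F_\alpha^\omega$ consist of the {\em linearizable} elements, those analytically conjugate to the rotation $R_\alpha$. Let $F^\omega_\alpha(\OO)$ consist of the elements orbit equivalent to $\OO$.

Two arithmetic classes are relevant. The number $\alpha$ is {\em Brjuno} if the denominators of its convergents satisfy $\sum q_n^{-1}\log q_{n+1}<\infty$. It belongs to $\HH$ if $\Lin_\alpha=F^\omega_\alpha$. Yoccoz \cite{Y3} described $\HH$ in terms of continued fractions, and showed that it lies strictly between the Diophantine and the Brjuno numbers. Our results are the following.

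\begin{Theorem}\label{main}
Let $\alpha$ be irrational, and let $\OO$ be an odometer of product type which is not of type ${\rm II}_1$.
\begin{enumerate}
\item $\Lin_\alpha$ is dense in $F^\omega_\alpha$.
\item If $\alpha$ is not Brjuno, then $F^\omega_\alpha(\OO)$ is dense in $F^\omega_\alpha$.
\item If $\alpha$ is Brjuno, then the closure of $F^\omega_\alpha(\OO)$ is $F^\omega_\alpha\setminus\Lin_\alpha$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{smooth}
If $\alpha\notin\HH$, then $F^\omega_\alpha(\OO)$ is $C^\infty$-dense in $F_\alpha$ for every odometer $\OO$ of product type. If $\alpha\in\HH$, it is empty unless $\OO$ is of type ${\rm II}_1$.
\end{Theorem}

Thus the theorems of Matsumoto and Kunde hold with analytic examples for every rotation number which permits this. Theorem \ref{main} (1) is the analytic counterpart of Yoccoz's $C^\infty$ density theorem \cite{Y2}, and we know of no earlier proof of it. The strip of convergence in Theorem \ref{main} may be narrower than the strip on which the limit is defined.

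The method is renormalization and its inverse, due in this context to Yoccoz \cite{Y3}, who used the inverse to construct non linearizable examples. The functions $\Phi_\alpha$ below are smooth versions of those in his description of $\HH$. Gluing by the Beltrami equation (see e.g.\ \cite{GY}), comparison of a map with a flow, and summation of Schwarzian derivatives over disjoint sets (see \cite{Y1}) are known devices. Finding the odometer on a Cantor set of positive measure follows \cite{Ka,M,Ku}. Two further ingredients are needed. One is a renormalization whose fundamental domain crosses the whole strip, so that it can be inverted near any given diffeomorphism. The other is an inverse renormalization with prescribed derivatives on the real line.

\section{Renormalization method}

Write $R_a(z)=z+a$ and $T=R_1$. Put
$$y(z)=2\pi|\Im z|,\qquad S_r=\{y(z)<r\},\qquad \|\varphi\|_r=\sup_{S_r}|\varphi|,$$
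and let $Q(a,b,h)=\{a\leq\Re t\leq b,\ |\Im t|\leq h\}$. The letter $C$ denotes absolute constants, which may change from line to line, and $c_0,\dots,c_4$ are fixed large absolute constants.

Let $D(\alpha)$ be the set of analytic diffeomorphisms of $\R$ which commute with $T$ and have translation number $\alpha$. Translation numbers are always irrational. Let $D(\alpha,r)$ consist of those $f\in D(\alpha)$ which extend holomorphically to $S_r$ with $\|f-R_\alpha\|_r\leq1$. The difference $\varphi$ of two elements of $D(\alpha)$ is periodic and has a real zero. Its Fourier series therefore gives
\begin{equation}\label{decay}
|\varphi^{(k)}(z)|\leq C\|\varphi\|_r\,e^{y(z)-r}\qquad(y(z)\leq r-1,\ 0\leq k\leq3).
\end{equation}

Call $f\in D(\alpha)$ and $g\in D(\alpha')$ {\em equivalent} if the groups $\langle f,T\rangle$ and $\langle g,T\rangle$ are conjugate by an analytic diffeomorphism of $\R$. In that case $\alpha$ and $\alpha'$ lie in one $GL(2,\Z)$-orbit, so both or neither are Brjuno. Likewise both or neither of $f,g$ are linearizable. We say that an increasing analytic diffeomorphism $\psi$ of $\R$ {\em links} $f$ to $g$ if
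$$\psi T=f\psi,\qquad \psi g=T\psi.$$
Then $f$ and $g$ are equivalent, and $\alpha'=1/\alpha$.

We use the following form of Krieger's theorem \cite{Kr}.

\smallskip
\noindent{\bf (K)} {\em Two ergodic nonsingular automorphisms which are not of type ${\rm II}_1$ are orbit equivalent if and only if their associated flows are isomorphic.}
\smallskip

The associated flow is unchanged by restricting the orbit relation to a set of positive measure, or by multiplying it by a relation of type ${\rm II}_1$. The orbit relation of $f$ on $S^1$ is the restriction to $[0,1)$ of that of $\langle f,T\rangle$. It is of type ${\rm II}_1$ exactly when this group preserves a Radon measure equivalent to $m$. Hence equivalent diffeomorphisms are orbit equivalent.

For irrational $\alpha_0\in(0,1/2)$, the nearest integer algorithm defines
$$1/\alpha_n=a_n+\sigma_n\alpha_{n+1},\qquad a_n\in\Z,\ a_n\geq2,\quad\sigma_n=\pm1,\quad\alpha_{n+1}\in(0,1/2).$$
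For $g\in D(1/\alpha_n)$ set $g^\flat(t)=\sigma_n(g(\sigma_nt)-a_n)$. Then $g^\flat$ is equivalent to $g$, and $g\mapsto g^\flat$ is a bijection onto $D(\alpha_{n+1})$ which preserves every distance $\|\cdot\|_r$. Put
$$\ell_n=\log(1/\alpha_n),\qquad\beta_n=\alpha_0\cdots\alpha_{n-1},\qquad B(\alpha_n)=\beta_n^{-1}\sum_{k\geq n}\beta_k\ell_k.$$
The function $B$ differs from the usual Brjuno function by a bounded amount \cite{MMY}, and is finite exactly at the Brjuno numbers. We quote two results of Yoccoz (\cite{Y3}; see also \cite{EFK}).

\smallskip
\noindent{\bf (Y1)} {\em If $f\in D(\alpha_0,r)$ and $r\geq B(\alpha_0)+C$, then $f$ is linearizable.}

\noindent{\bf (Y2)} {\em If $\alpha$ is Brjuno and $r>0$, then every $f\in D(\alpha)$ with $\|f-R_\alpha\|_r$ small enough is linearizable.}
\smallskip

\noindent
The original form of (Y1) assumes that $f$ is injective on the strip. By (\ref{decay}) this holds on $S_{r-C}$.

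For $0<\alpha<1/2$ and $\ell=\log(1/\alpha)$, define
$$\Phi_\alpha(r)=\int_{-\infty}^r\frac{dv}{\alpha+e^{-v}}=\frac1\alpha\log(1+\alpha e^r),$$
and write $\Phi_n=\Phi_{\alpha_n}$. We have
\begin{gather}
\Phi_\alpha'\geq3/2\ \text{ on }[2,\infty),\qquad \Phi_\alpha(r)\geq4r/3\ \text{ for }r\geq18,\label{phi1}\\
(r-\ell)/\alpha\leq\Phi_\alpha(r)\leq e^r\ \text{ for all }r,\label{phi2}\\
\Phi_\alpha(r)\leq(r-\ell+1)/\alpha\ \text{ for }r\geq\ell,\qquad\Phi_\alpha(r)\geq e^r/2\ \text{ for }r\leq\ell.\label{phi3}
\end{gather}
Given $u_0\geq18$, let $u_{n+1}=\Phi_n(u_n)$. Call the pair $(\alpha_0,u_0)$ {\em subcritical} if $u_n\leq\ell_n$ for infinitely many $n$.

\begin{lemma}\label{arith}
{\rm(1)} If $(\alpha_0,u_0)$ is not subcritical, then $B(\alpha_n)\leq u_n+2$ for all large $n$.

{\rm(2)} If $u_n>B(\alpha_n)$ for some $n$, then $(\alpha_0,u_0)$ is not subcritical and $\inf_k\beta_ku_k>0$.
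\end{lemma}

\begin{proof}
(1) For large $k$, (\ref{phi3}) gives $\beta_{k+1}u_{k+1}\leq\beta_k(u_k-\ell_k+1)$. Sum over $k\geq n$.

(2) By (\ref{phi2}), the sequence $\beta_k(u_k-B(\alpha_k))$ is nondecreasing. Moreover $B(\alpha_k)\geq\ell_k$.
\end{proof}

Theorem \ref{main} follows from the next two propositions.

\begin{proposition}\label{tower}
Let $f\in D(\alpha)$ and $r_0\geq10c_0$. There are $\alpha_0\in(0,1/2)$ and diffeomorphisms $f_n\in D(\alpha_n,r_n)$ equivalent to $f$, where $r_{n+1}\geq\Phi_n(r_n-c_0)$, with the following property. If $c$ is a constant and $g_n\in D(\alpha_n,r_n-c)$ for all large $n$, then $f$ is the analytic limit of a sequence $\tilde f_n\in D(\alpha)$ with $\tilde f_n$ equivalent to $g_n$.
\end{proposition}

\begin{proposition}\label{model}
Let $(\alpha_0,u_0)$ be subcritical with $u_0\geq2c_1$, and let $\OO$ be as in Theorem \ref{main}. Then some element of $D(\alpha_0,u_0-c_1)$ is orbit equivalent to $\OO$.
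\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{tower} to $f\in F^\omega_\alpha$ with $r_0$ large. The choice $g_n=R_{\alpha_n}$ gives (1).

Assume that $\alpha$ is not Brjuno or that $f$ is not linearizable. We claim that
\begin{equation}\label{sub}
(\alpha_n,r_n-6c_0)\ \text{ is subcritical for every }n.
\end{equation}
Let $u_n=r_n-6c_0$ and $u_{k+1}=\Phi_k(u_k)$ for $k\geq n$. By (\ref{phi1}),
$$r_{k+1}-u_{k+1}\geq\tfrac32(r_k-u_k-c_0)\geq\tfrac54(r_k-u_k).$$
If the claim fails, Lemma \ref{arith} shows that $\alpha$ is Brjuno and that $r_k-B(\alpha_k)\to\infty$. By (Y1), some $f_k$ is linearizable, and so is $f$. This contradiction proves (\ref{sub}).

Proposition \ref{model} now provides $g_n\in D(\alpha_n,r_n-6c_0-c_1)$ orbit equivalent to $\OO$. By Proposition \ref{tower}, $f$ is in the closure of $F^\omega_\alpha(\OO)$.

Finally let $\alpha$ be Brjuno and $f\in\Lin_\alpha$. After an analytic conjugation, (Y2) shows that the terms of any sequence converging to $f$ are eventually linearizable, hence of type ${\rm II}_1$. So $f$ is not in that closure.
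\end{proof}

\section{Surgery along a cut}

All holomorphic maps in this section commute with complex conjugation. We begin with two standard facts, in the quantitative form that we need.

\begin{lemma}\label{beltrami}
Let $\mu$ be a compactly supported measurable function on $\C/\Z$ with $\mu(\bar z)=\overline{\mu(z)}$ and $\|\mu\|_{L^\infty}+\|\mu\|_{L^1}\leq\epsilon\leq1/C$. There is a quasiconformal homeomorphism $w$ of $\C$ with Beltrami coefficient $\mu$ which commutes with $T$ and with conjugation, fixes a prescribed real point, and satisfies $|w-\id|\leq C\epsilon$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be convolution with $\cot\pi z$ on $\C/\Z$, so that $\bar\partial\mathcal C=\id$. The singular integral $\mathcal S=\partial\mathcal C$ is bounded on $L^2$ and $L^4$. The Neumann series solves $h=\mu(1+\mathcal Sh)$ with $\|h\|_{L^2}+\|h\|_{L^4}\leq C\epsilon$. Also
$$\|h\|_{L^1}\leq\|\mu\|_{L^1}+\|\mu\|_{L^2}\|\mathcal Sh\|_{L^2}\leq C\epsilon.$$
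The kernel is in $L^{4/3}$ near its pole and bounded elsewhere, so $|\mathcal Ch|\leq C\epsilon$. The map $\id+\mathcal Ch$ solves the Beltrami equation and is proper of degree one, so it is a homeomorphism. Subtract a real constant.
\end{proof}

\begin{lemma}\label{glue}
Let $a\leq-2$, $b\geq2$, $h>0$ and $0<\delta\leq1$. Let $E=T+e$ be holomorphic on $Q(a-3,b+3,h+\delta)$, and suppose that the area integral $I$ of $|e|$ over this rectangle is at most $\delta^4/C$. Then there is a univalent map $\chi$ on $Q(a,b,h)$ with
$$\chi E=T\chi,\qquad|\chi-\id|\leq C\delta^{-3}I.$$
If $E$ extends to an analytic diffeomorphism of $\R$ without fixed points, then $\chi$ extends to an analytic diffeomorphism of $\R$ conjugating $E$ to $T$.
\end{lemma}

\begin{proof}
Put $h'=h+3\delta/4$ and $\epsilon=C\delta^{-3}I$. We apply the mean value inequality on $Q(a-2,b+2,h')$. It shows that $\epsilon$ bounds the integral of $|e|+|e'|$, and also its sum over any set of points with mutual distances at least $1/2$.

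Let $\eta$ be a fixed smooth function equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Set $\theta(t)=t+\eta(\Re t)e(t-1)$. Then $\theta T=E\theta$ for $|\Re t|\leq1/3$. Extend the Beltrami coefficient of $\theta$ on $Q(0,1,h')$ periodically, and by $0$ elsewhere. Let $w$ be given by Lemma \ref{beltrami}. Then $\chi=w\theta^{-1}$ is holomorphic on $Q(-1/4,5/4,h+\delta/2)$. There it is $C\epsilon$-close to the identity and satisfies $\chi E=T\chi$.

A point $t\in Q(a-1/2,b+1/2,h+\delta/4)$ is brought into this rectangle by an iterate $E^k$, $k\in\Z$, with $|E^k(t)-t-k|\leq\epsilon$. Put $\chi(t)=\chi(E^k(t))-k$. Cauchy's estimate gives $|\chi'-1|\leq1/2$ on $Q(a,b,h)$, hence univalence. The same formula extends $\chi$ along $\R$.
\end{proof}

Let $Y$ be a $1$-periodic holomorphic function near $\bar S_r$ which is positive on $\R$. Define
$$P=\int_0^1\frac{dx}{Y(x)},\qquad H=H(Y,r)=\inf\int\frac{|dz|}{|Y(z)|},$$
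where the infimum is over all paths in $\bar S_r$ from $\R$ to $\partial S_r$.

\begin{lemma}\label{flow}
The equation $\Psi'=Y(\Psi)$ has a holomorphic solution
$$\Psi:\{|\Im t|\leq H\}\to\bar S_r$$
which is real on $\R$ and satisfies $y(\Psi(iH))=r$. For $j\in\Z$, we have $\Psi(t)=\Psi(t')+j$ if and only if $t=t'+jP$.
\end{lemma}

\begin{proof}
Take a real solution $\Psi$; it satisfies $\Psi R_P=T\Psi$. Continue it along vertical lines. The image of a vertical segment has the same length for $|dz|/|Y|$ as the segment itself. So the solution stays in $\bar S_r$ up to height $H$.

Suppose that it did not reach $\partial S_r$. By periodicity it would extend, with values in $S_r$, to a strip of height $H'>H$. Every path of length less than $H'$ starting on $\R$ would lift through the local isometry $\Psi$, and so would stay in $S_r$. This contradicts the definition of $H$. After a real translation of $t$, we thus have $y(\Psi(iH))=r$.

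Trajectories of $iY$ cross $\R$ only upwards, so $\Im\Psi(t)$ has the sign of $\Im t$. Let $\Psi(t)=\Psi(t')+j$ and $v=t-t'$. By uniqueness of solutions, $\Psi(v/2)=\Psi(-v/2)+j$. Hence $v$ is real and $\Psi R_v=T^j\Psi$, so $v=jP$.
\end{proof}

The arc $\Psi(i[-H,H])$ crosses the strip. We shall cut along it and reglue. Assume the following.

\smallskip
\noindent
$(*)$ {\em We have $P\geq1.9$ and $|Y|\leq2/3$ on $\bar S_r$. The map $f\in D(\alpha)$ is holomorphic on $\bar S_r$, with $|f-\id|\leq1$ and $|f'-1|\leq1/2$. There is a holomorphic map $E$ on $\{|\Im t|\leq H-1\}$ with $\Psi E=f\Psi$ and $|E-T|\leq1/100$.}

\begin{lemma}\label{surgery}
Assume $(*)$. Let $r'>0$ and $0<L\leq H-4$ satisfy $y(\Psi(iL))\geq r'+50$. Let $\gamma$ be an analytic diffeomorphism of $\R$ which commutes with $E$ and satisfies $\gamma R_P>\id$. Suppose that $\gamma$ extends holomorphically to $Q(-2,2,L+1)$, with
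\begin{equation}\label{gamma}
|\gamma(t)-t|\leq\delta e^{y(t)-2\pi L},\qquad\delta\leq1/C.
\end{equation}
Then there are increasing analytic diffeomorphisms $\tilde f$ and $\tilde\Psi$ of $\R$ such that
$$\tilde\Psi E=\tilde f\tilde\Psi,\qquad\tilde\Psi\gamma R_P=T\tilde\Psi,\qquad\tilde\Psi(0)=\Psi(0),\qquad\|\tilde f-f\|_{r'}\leq C\delta.$$
If $E=T$, then $\tilde\Psi$ is holomorphic with $|\tilde\Psi-\Psi|\leq C\delta$ on $Q(-1,P+1,1/2)$, and is univalent on $Q(-1,1,1/2)$.
\end{lemma}

\begin{proof}
Let $\eta$ be a fixed smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/10,\infty)$. Put
$$\theta(t)=t+\eta(\Re t)(\gamma(t)-t),\qquad V=Q(0,\tfrac1{10},L),\qquad Z=Q(-\tfrac54,\tfrac14,L-1).$$
Let $\mu$ be the Beltrami coefficient of $\theta\Psi^{-1}$ on $\Psi(V)$, extended periodically and by $0$ elsewhere. By (\ref{gamma}) and $|\Psi'|\leq1$, we have $\|\mu\|_{L^\infty}+\|\mu\|_{L^1}\leq C\delta$. Let $w$ be given by Lemma \ref{beltrami}, fixing $\Psi(0)$. Since $|\Psi'|\leq2/3$,
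\begin{equation}\label{top}
y(\Psi(t))\geq r'+39\quad\text{if }|\Re t|\leq3/2\text{ and }L-2\leq|\Im t|\leq L.
\end{equation}

Define a map $\hat f$ on $S_{r'+10}$, commuting with $T$, by
$$\hat f=\Psi\theta^{-1}E\theta\Psi^{-1}\ \text{ on }\Psi(Z),\qquad\hat f=f\ \text{ off }\Psi(Z)+\Z.$$
The integer translates of $\Psi(Z)$ are disjoint because $P>3/2$. Near the vertical sides of $Z$ we have $\theta^{-1}E\theta=E$, since $\gamma$ commutes with $E$. By (\ref{top}), the images of the horizontal sides miss $S_{r'+10}$. So $\hat f$ is a smooth local diffeomorphism, and $|\hat f-f|\leq C\delta$.

We check that $\hat f$ preserves the conformal structure $\mu$. The rectangle $Q(-3/2,3/2,L)$ meets $V+P\Z$ only in $V$. So $\theta\Psi^{-1}$ is a conformal chart for $\mu$ on the image of its interior. In this chart, $\hat f$ on $\Psi(Z)$ is the holomorphic map $E$.

Next let $z\in S_{r'+10}$ lie outside $\Psi(Z)+\Z$. Then $\mu(z)=0$ by (\ref{top}). Suppose that $f(z)=\Psi(t)+j$ with $t\in V$. Since $y(f(z))<r'+17$, we have $|\Im t|<L-2$, so $t=E(t')$ with $t'\in Z$. Injectivity of $f$ gives $z=\Psi(t')+j$, a contradiction. Hence $\mu(f(z))=0$.

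It follows that $\tilde f=w\hat fw^{-1}$ is holomorphic on $S_{r'}$, and $\|\tilde f-f\|_{r'}\leq C\delta$.

The map $\theta$ is a diffeomorphism of $\R$. The map $\tilde\Psi=w\Psi\theta^{-1}$ is conformal near each point of $\theta((-P+1/10,P))$. For $-P+1/10<t<0$ we have $\theta(t)=t$ and $\theta(t+P)=\gamma(t+P)$. Therefore $\tilde\Psi\gamma R_P=T\tilde\Psi$ at these points, and this equation extends $\tilde\Psi$ to an analytic diffeomorphism of $\R$. The equation $\tilde\Psi E=\tilde f\tilde\Psi$ holds on $\theta(Z\cap\R)$, hence everywhere.

If $E=T$, then (\ref{gamma}) holds on a whole strip. So $w\Psi\theta^{-1}$ is univalent and $C\delta$-close to $\Psi$ on $Q(-3/2,P-1/10,3/4)$. One application of $\tilde\Psi\gamma R_P=T\tilde\Psi$ gives the last assertion.
\end{proof}

\section{Approximation: the proof of Proposition \ref{tower}}

The main step is the following lemma.

\begin{lemma}\label{step}
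Let $0<\alpha<1/2$, $r\geq2c_0$ and $f\in D(\alpha,r)$. Then $f$ is linked to some $g\in D(1/\alpha,r_+)$ with $r_+\geq\Phi_\alpha(r-c_0)$.

Moreover, for each $0<r'\leq r-c_0$ there is $r'_+>0$ with
$$r_+-r'_+\geq\tfrac32(r-r')-c_0$$
and the following property. For any $\tilde g\in D(1/\alpha)$ with $\|\tilde g-g\|_{r'_+}\leq1$, there is $\tilde f\in D(\alpha)$ linked to $\tilde g$ with $\|\tilde f-f\|_{r'}\leq\|\tilde g-g\|_{r'_+}$.
\end{lemma}

\begin{proof}
{\sc Step 1.} {\em A vector field.}
Let $X=f-\id$ and $\omega(z)=e^{y(z)-r}$. By (\ref{decay}), $X-\alpha$ and its first three derivatives are $O(\omega)$. We work on $\bar S_{r_1}$ and within a bounded distance of it, where $r_1=r-c_2$ and $c_2$ is so large that all $O(\omega)$ terms are small.

Let $\kappa$ be the holomorphic function near $2$ defined by $\kappa(2\cosh\theta)=\theta/\sinh\theta$. Set
$$q=(f')^{-1/2},\qquad Y=Y[f]=\kappa(q+q^{-1}+q'X)\,qX.$$
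Then $Y=X(1+O(\omega))$. Thus $Y$ is positive on $\R$, and
\begin{equation}\label{Ybound}
|Y(z)|\leq\alpha+C\omega(z)\leq\alpha+e^{y(z)-r_1},\qquad |Y|\leq 2/3.
\end{equation}
Also $P\geq1.9$.

The formula for $Y$ is equivariant under affine changes of coordinate, and it is exact for M\"obius maps. Indeed, let $M(u)=(au+b)/(cu+d)$, where the matrix $A$ has determinant $1$ and trace near $2$. Then
$$q=cu+d,\qquad q+q^{-1}+q'X=a+d,\qquad qX=b+(a-d)u-cu^2.$$
So $Y[M]$ is the vector field of the matrix $\kappa(a+d)\bigl(A-\frac{a+d}2\bigr)=\log A$, and its time one map is $M$.

We claim that, for $z\in\bar S_{r_1}$ with $\xi=X(z)\neq0$,
\begin{equation}\label{time}
\Bigl|\int_z^{f(z)}\frac{d\zeta}{Y(\zeta)}-1\Bigr|\leq C\omega(z)|Y(z)|^2,
\end{equation}
where the integral is along the segment. On the disc $|u|\leq10$, consider $f_z(u)=(f(z+\xi u)-z)/\xi$. It satisfies
$$f_z(0)=1,\qquad f_z'=1+O(\omega),\qquad Y[f_z]=1+O(\omega).$$
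Its Schwarzian derivative $Sf_z$ is $O(\omega|\xi|^2)$. Let $M$ be the M\"obius map with the same $2$-jet at $0$. The function $(f_z')^{-1/2}$ solves $q''=-\frac12(Sf_z)q$, while $(M')^{-1/2}$ solves $q''=0$ with the same initial data. Hence $f_z-M$ is $O(\omega|\xi|^2)$ in the $C^2$ norm, and $Y[f_z]-Y[M]=O(\omega|\xi|^2)$. Since $M(0)=1$, we have $\int_0^1du/Y[M](u)=1$. This proves (\ref{time}).

\smallskip
{\sc Step 2.} {\em Renormalization.}
Let $H=H(Y,r_1)$, and take $\Psi$ from Lemma \ref{flow}. Define
$$E(t)=t+1+e(t)=t+\int_{\Psi(t)}^{f(\Psi(t))}\frac{d\zeta}{Y(\zeta)}.$$
Since $Y$ is nearly constant on the disc used above, $\Psi E=f\Psi$ for $|\Im t|\leq H-1$. By (\ref{time}), $|e|\leq C\omega(\Psi)|\Psi'|^2$. In particular $(*)$ holds, with $r_1$ in place of $r$.

The function $e$ has period $P$, and $\Psi$ induces an injection of $\{|\Im t|\leq H\}/P\Z$ into $\C/\Z$. A change of variables therefore gives
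$$\iint_{Q(0,P,H)}|e|\leq C\iint_{\bar S_{r_1}/\Z}\omega\leq Ce^{-c_2},$$
however large $P$ and $H$ may be.

By Lemma \ref{glue}, there is a map $\chi$ on $Q(-3,P+3,H-1)$ with $\chi E=T\chi$ and $|\chi-\id|\leq Ce^{-c_2}$. It extends along $\R$. The map $\Psi\chi^{-1}$ links $f$ to $g=\chi R_P\chi^{-1}$, so $g\in D(1/\alpha)$. We have $|g-R_P|\leq Ce^{-c_2}$ on $Q(-2,2,H-2)$, and by periodicity on the whole strip of that height. Thus $g\in D(1/\alpha,r_+)$ with $r_+=2\pi(H-2)$. By (\ref{Ybound}),
$$2\pi H\geq\int_0^{r_1}\frac{dy}{\alpha+e^{y-r_1}}\geq\Phi_\alpha(r_1)-1.$$
With (\ref{phi1}) this gives $r_+\geq\Phi_\alpha(r-c_0)$, if $c_0$ is large.

\smallskip
{\sc Step 3.} {\em The inverse.}
Choose $L\in(0,H)$ with $y(\Psi(iL))=r'+50$, and put $r'_+=2\pi L+c_3$. Since $|\Psi'|\leq2/3$,
$$2\pi(H-L)\geq\tfrac32(r_1-r'-50).$$
If $c_0$ is large compared with $c_2$ and $c_3$, this gives $L\leq H-4$ and the required bound for $r_+-r'_+$.

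Given $\tilde g$, set $\gamma=\chi^{-1}\tilde gg^{-1}\chi$. It commutes with $E$, and $\gamma R_P=\chi^{-1}\tilde g\chi$. By (\ref{decay}) applied to $\tilde g-g$, the bound (\ref{gamma}) holds with
$$\delta=Ce^{-c_3}\|\tilde g-g\|_{r'_+}.$$
Lemma \ref{surgery} yields $\tilde f$, which is linked to $\tilde g$ by $\tilde\Psi\chi^{-1}$. For $c_3$ large, it satisfies the required estimate.
\end{proof}

To start the iteration we need a wide strip. The fact that deep renormalizations have wide strips is due to Yoccoz \cite{Y3}. We derive it from his real estimates.

\begin{lemma}\label{start}
Any $f\in D(\alpha)$ is equivalent to some $f_0\in D(\alpha_0,r_0)$, where $\alpha_0\in(0,1/2)$ and $r_0$ is prescribed. If $g_k\in D(\alpha_0)$ converges analytically to $f_0$, then there are $\tilde f_k\in D(\alpha)$, equivalent to $g_k$ for large $k$, which converge analytically to $f$.
\end{lemma}

\begin{proof}
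Let $p_n/q_n$ be the convergents of $\alpha$, and set
$$W_n=f^{q_n}T^{-p_n},\qquad d_n=|W_n(0)|,\qquad M_n=\max_\R|W_n-\id|.$$
Then $M_n\to0$. By \cite{Y1} (see also \cite{EFK}), with constants depending on $f$,
$$\sum_{i<q_{n+1}}(f^i)'(0)^2=O\Bigl(\frac{M_n}{d_n^2}\Bigr),\qquad
\frac{(f^j)''(0)}{(f^j)'(0)}=O\Bigl(\frac{M_n^{1/2}}{d_n}\Bigr)\quad(0\leq j\leq q_{n+1}),$$
and $\log W_n'=O(M_n^{1/2})$ on $\R$.

Fix $R=r_0+20$. We claim that for $n$ large and $j\leq q_{n+1}$, the map $f^j$ is holomorphic on the disc $|z|\leq Rd_n$, and
$$(f^j)'(z)/(f^j)'(0)=1+O(M_n^{1/2})$$
there, with a constant depending on $f$ and $R$.

Suppose that this ratio is within $1/2$ of $1$ for all $i<j$. The images of the disc under these $f^i$ are within $O(M_n^{1/2})$ of $\R$. So $f^j$ is defined and locally injective on the disc, and the chain rule gives $Sf^j=O(M_n/d_n^2)$. The function $q=((f^j)'/(f^j)'(0))^{-1/2}$ satisfies
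$$q''=-\tfrac12(Sf^j)q,\qquad q(0)=1,\qquad q'(0)=O(M_n^{1/2}/d_n).$$
Hence $q=1+O(M_n^{1/2})$, which closes the induction.

The maps $W_n$ and $W_{n+1}$ generate $\langle f,T\rangle$. Rescale them linearly so that $W_n(0)=1$. As $n\to\infty$, uniformly on $|z|\leq R$, the first tends to $T$. The second differs by $o(1)$ from a translation of length at most $2$, because $W_{n+1}(0)$ lies between $W_n^{-1}(0)$ and $0$.

Lemma \ref{glue} conjugates $W_n$ to $T$ by a map close to the identity on $Q(-8,8,r_0+1)$. Then $W_{n+1}$ becomes a map which commutes with $T$ and is close to a translation on $S_{r_0}$. Composing with a power of $T$, and conjugating by $t\mapsto-t$ if necessary, we obtain $f_0$.

For the second assertion, write
$$T=\varphi\,U(f_0,T)\,\varphi^{-1},\qquad f=\varphi\,U'(f_0,T)\,\varphi^{-1},$$
where $\varphi$ is an analytic diffeomorphism and the words $U,U'$ form a basis of $\Z^2$. Replace $f_0$ by $g_k$ in these words. We get commuting diffeomorphisms $T_k\to T$ and $f_k^\circ\to f$, the convergence being uniform on a fixed complex neighbourhood of any given compact interval. Lemma \ref{glue}, with $h=\delta$ small and fixed, gives $\chi_k\to\id$ conjugating $T_k$ to $T$. Take $\tilde f_k=\chi_kf_k^\circ\chi_k^{-1}$. Its translation number is $\alpha$, since $g_k$ and $f_0$ have the same translation number.
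\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
Take $f_0$ from Lemma \ref{start} and $r_0'=1$. Apply Lemma \ref{step} to $(f_n,r_n,r'_n)$ and set $f_{n+1}=g^\flat$, $r_{n+1}=r_+$ and $r'_{n+1}=r'_+$. Then $r_{n+1}-r'_{n+1}\geq\frac54(r_n-r_n')$. So the induction continues, and $r_n-r'_n\to\infty$. By (\ref{decay}),
$$\|g_n-f_n\|_{r'_n}\leq Ce^{c+r_n'-r_n}\to0.$$
Applying the second part of Lemma \ref{step} $n$ times, we get an element of $D(\alpha_0)$ which is equivalent to $g_n$ and lies within the same distance of $f_0$ on $S_1$. Lemma \ref{start} completes the proof.
\end{proof}

\section{Odometers: the construction of $f_n$}

In this section and the next we prove Proposition \ref{model}. We apply the surgery to time one maps of explicit vector fields.

\begin{lemma}\label{inverse}
Let $0<\alpha<1/2$ and $s>0$. Let $X$ be a real trigonometric polynomial, positive on $\R$, with $\int_0^1dx/X=1/\alpha$ and $\|X-\alpha\|_{s+120}\leq10^{-3}$. Suppose that $g\in D(1/\alpha,s_+)$, where
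$$s_+\geq2\pi H(X,s+100)+k,\qquad k\geq C.$$
Then some $f\in D(\alpha,s)$ is linked to $g$ by a map $\psi$ with $\psi(0)=0$ and
$$|\psi'(t)-X(\psi(t)+x_0)|\leq Ce^{-k}\qquad(0\leq t\leq g(0)).$$
Here $x_0\in\R$ depends only on $X$ and $s$. The map $\psi$ is univalent on $Q(-1,1,1/2)$, and is holomorphic on $Q(-1,1/\alpha+1,1/2)$ with a bound independent of $g$.
\end{lemma}

\begin{proof}
Let $r=s+100$ and $Y=X(\cdot+x_0)$, where $x_0$ is chosen so that $\Psi(0)=0$ in Lemma \ref{flow}. The time one map of $Y$ is $10^{-3}$-close to $R_\alpha$ on $\bar S_r$. It satisfies $(*)$ with $E=T$ and $P=1/\alpha$. Apply Lemma \ref{surgery} with $r'=s$, $L=H-4$ and $\gamma=gR_{-P}$. By (\ref{decay}) we may take $\delta=Ce^{-k}$. Put $f=\tilde f$ and $\psi=\tilde\Psi$, and use Cauchy's estimate for $\tilde\Psi-\Psi$.
\end{proof}

A {\em profile of size} $K\geq1$ is an even real trigonometric polynomial $p$, nonnegative on $\R$, such that
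$$p(1/2)=0,\qquad|p(z)|\leq e^{K(1+y(z))}\ \text{ on }\C,\qquad p\geq e^{-K}\ \text{ on }i\R.$$

\begin{lemma}\label{three}
Let $0<\alpha<1/2$, $\ell=\log(1/\alpha)$, $s\geq c_4$ and $g\in D(1/\alpha,s_+)$. In each of the following cases, Lemma \ref{inverse} yields $f\in D(\alpha,s)$ linked to $g$ by a map $\psi$.
\begin{itemize}
\item[(i)] $s_+\geq\Phi_\alpha(s+c_4)$.
\item[(ii)] $s_+\geq(\max(s-\ell,0)+3k)/\alpha$ with $k\geq c_4$. In this case
$$|\log(\psi'/\alpha)|\leq Ce^{-k}\quad\text{on }[0,g(0)].$$
\item[(iii)] $p$ is a profile of size $K$, $\ell\geq4Ks$ and $s_+\geq e^{3Ks}$. In this case, with $\lambda=e^{-2Ks}$,
$$|\psi'-\lambda p(\psi+x_0)|\leq C\lambda^2\quad\text{on }[0,g(0)].$$
\end{itemize}
\end{lemma}

\begin{proof}
We always bound $H$ by the length of a segment of the imaginary axis.

(i) Take $X=\sqrt{\alpha^2+b^2}+b\cos2\pi z$ with $b=e^{-s-130}$. Then $\int_0^1dx/X=1/\alpha$. On the imaginary axis $X\geq\alpha+e^{y-s-131}$, so $2\pi H\leq\Phi_\alpha(s+131)$. Now use (\ref{phi1}).

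(ii) Use the same field with $s$ replaced by $\max(s,\ell+k)$. On $\R$ we have $|X-\alpha|\leq\alpha e^{-k}$. By (\ref{phi3}),
$$s_+-2\pi H\geq(2k-132)/\alpha\geq k+\ell.$$
So the error in Lemma \ref{inverse} is at most $C\alpha e^{-k}$.

(iii) Take $X=\lambda p+b$. Since $p$ has a real zero, some $b\in(0,\alpha]$ gives $\int_0^1dx/X=1/\alpha$. Note that $b\leq\alpha\leq\lambda^2$. We have $\|X-\alpha\|_{s+120}\leq\alpha+e^{-K(s-121)}$ and
$$2\pi H\leq(s+100)e^K/\lambda\leq e^{3Ks}/2.$$
So Lemma \ref{inverse} applies with $k=4Ks$.
\end{proof}

Let $\nu$ be a positive probability vector on a finite set $A$, and let $0<\epsilon\leq1/100$. A profile $p$ of size $K$ {\em represents} $(\nu,\epsilon)$ if $e^{-K}\leq\epsilon\min\nu$ and there are disjoint sets $I_a\subset S^1$ ($a\in A$), each a union of at most two arcs, such that
$$m(I_a)\geq(1-\epsilon)\nu(a),\qquad|\log(p/\nu(a))|\leq\epsilon\ \text{ on }I_a.$$

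\begin{lemma}\label{profile}
Every pair $(\nu,\epsilon)$ is represented by a profile. If $A$ is a single point, the size can be taken to be $\epsilon^{-3}+2$.
\end{lemma}

\begin{proof}
For odd $K$, the function $p_K=1-\sin^{2K}\pi z$ is a profile of size $K$. For $|x|\leq(1-\epsilon)/2$ we have $\sin^{2K}\pi x\leq e^{-K\epsilon^2}$. Taking $K\geq\epsilon^{-3}$ proves the second assertion.

In general, choose disjoint compact symmetric sets $I_a\subset(-1/2,1/2)$ of the required form. Take $p=(q^2+\eta)p_K$, where $q$ is an even real trigonometric polynomial close to $\sqrt{\nu(a)}$ on $I_a$, $\eta>0$ is small and $K$ is large. Since $q$ is real on $i\R$, this is a profile of some size.
\end{proof}

Now let $(\alpha_0,u_0)$ be subcritical, with $u_0\geq2c_1$ and $c_1=6c_4$. Recall that $u_n\geq(4/3)^nu_0$.

\smallskip
{\sc The first levels.}
Put $v_0=u_0-c_1$ and $v_{n+1}=\Phi_n(v_n+c_4)$. By (\ref{phi1}), $u_n-v_n\geq(5/4)^nc_1$. Whenever $u_n\leq\ell_n$, (\ref{phi2}) and (\ref{phi3}) give
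$$v_{n+1}/u_{n+1}\leq2e^{c_4+v_n-u_n}.$$
So there are arbitrarily large $N$ with $v_N\leq10^{-9}u_N$. Fix one, large enough for the inequalities below.

By Lemma \ref{three} (i), every element of $D(\alpha_N,v_N)$ is equivalent to an element of $D(\alpha_0,v_0)$. It therefore suffices to find $f_N\in D(\alpha_N,v_N)$ orbit equivalent to $\OO$.

\smallskip
{\sc The levels $n\geq N$.}
Call $n\geq N$ {\em special} if $u_n\leq2\ell_n$. There are infinitely many special levels, which we number $n_{10}<n_{11}<\cdots$. Let $j(n)$ be the least $j$ with $n_j\geq n$, so that $j(n)\leq n$. Set
$$s_n=\vartheta_nu_n,\qquad\vartheta_n=\frac{1-1/n}{16\,j(n)^7}\geq n^{-8}.$$
Then $s_N\geq v_N$, and $s_n\geq c_4$ for all $n\geq N$.

If $n$ is not special, then $\vartheta_{n+1}-\vartheta_n\geq n^{-10}\geq6n/u_n$. Using $u_n>2\ell_n$ and (\ref{phi2}), we get
$$\frac{\max(s_n-\ell_n,0)+3n}{\alpha_n}\leq\Bigl(\vartheta_n+\frac{6n}{u_n}\Bigr)\frac{u_n-\ell_n}{\alpha_n}\leq s_{n+1}.$$
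So case (ii) of Lemma \ref{three} applies, with $s=s_n$, $s_+=s_{n+1}$ and $k=n$.

If $n=n_j$ and $K=j^7$, then $4Ks_n\leq u_n/4\leq\ell_n$. By (\ref{phi3}), $u_{n+1}\geq\Phi_n(u_n/2)\geq e^{u_n/2}/2$. Hence
$$e^{3Ks_n}\leq e^{u_n/4}\leq(n+1)^{-8}e^{u_n/2}/2\leq s_{n+1}.$$
So case (iii) applies to any profile of size $j^7$.

Let $\nu_1,\nu_2,\dots$ be the vectors which define $\OO$. Choose $10\leq j_1<j_2<\cdots$ so that $(\nu_i,2^{-i}/100)$ is represented by a profile of size $j_i^7$. Use that profile at the level $n_{j_i}$. For the other $j$, use a profile of size $j^7$ which represents the vector on a single point with $\epsilon=j^{-2}$. Denote by $(A^j,\nu^j,\epsilon_j)$ the data used at the level $n_j$. Then $\sum\epsilon_j<\infty$, and the odometer defined by the $\nu^j$ is $\OO$.

For $M>N$, start from $R_{\alpha_M}$ and descend to the level $N$ by Lemma \ref{three}. Let $M\to\infty$ and pass to a diagonal subsequence by Montel's theorem. For every $n\geq N$ we obtain
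$$f_n\in D(\alpha_n,s_n),\qquad g_n\in D(1/\alpha_n),\qquad g_n^\flat=f_{n+1},$$
and a map $\psi_n$ linking $f_n$ to $g_n$, with $\psi_n(0)=0$. It satisfies the estimate of (iii) if $n$ is special, and that of (ii) with $k=n$ otherwise.

These limits are diffeomorphisms. For $f_n$ this follows from (\ref{decay}). The map $\psi_n$ is not constant, because $\psi_nT=f_n\psi_n$. So it is univalent near $(-1,1)$ by Hurwitz's theorem, and the same equation extends it to $\R$.

\section{Odometers: the proof that $f_N$ is orbit equivalent to $\OO$}

We now regard each $f_n$ as acting on $S^1$. The map $\psi_n$ sends $J_n=[0,g_n(0))$ onto $[0,1)$. Define $\pi_n:S^1\to S^1$ by
$$\pi_n(\psi_n(t))=\sigma_nt\bmod1\qquad(t\in J_n).$$
Write $\pi_{l,n}=\pi_{n-1}\cdots\pi_l$ for $N\leq l\leq n$. Let $U_n'=(0,f_n(0))$ and $U_n=(f_n(0),1)$.

\begin{lemma}\label{comb}
{\rm(1)} Points $x,x'$ lie on one $f_n$-orbit if and only if $\pi_nx,\pi_nx'$ lie on one $f_{n+1}$-orbit. If $x'=f_n^kx$, then $\pi_nx'=f_{n+1}^{k'}\pi_nx$ with $|k'|\leq(|k|+1)/2$.

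{\rm(2)} The map $\pi_{l,n}$ is a smooth finite covering over each of $U_n$ and $U'_n$. Its degrees $d$ over $U_n$ and $d'$ over $U'_n$ satisfy $d'\leq2d$.
\end{lemma}

\begin{proof}
(1) Let $x=\psi_n(t)$ and $x'=\psi_n(t')$ with $t,t'\in J_n$. Both conditions say that $t$ and $t'$ lie on one orbit of $\langle g_n,T\rangle$. If $x'=f_n^kx$, then $t'=g_n^{k'}(t+k)$ for some $k'$. The bound on $k'$ follows from $g_n>T^2$.

(2) The map $\pi_n$ is a covering of degree $a_n$ over $U_{n+1}$, and of degree $a_n+\sigma_n$ over $U'_{n+1}$. In each case exactly one sheet lies in $U_n'=\psi_n((0,1))$, and the others lie in $U_n$. So the degrees $(d,d')$ of $\pi_{l,n}$ become
$$d_+=d'+(a_n-1)d,\qquad d'_+=d_++\sigma_nd$$
for $\pi_{l,n+1}$. Since $a_n\geq2$, we have $d'_+\leq2d_+$.
\end{proof}

Fix a special level $n=n_j$, and let $\lambda_j$, $x_0$ and $I_a$ be its data. We write $e^{\pm c}$ for a factor between $e^{-c}$ and $e^c$. Since $\lambda_j\leq e^{-s_n}\epsilon_j\min\nu^j$, Lemma \ref{three} (iii) gives
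$$\psi_n'=\lambda_j\nu^j(a)e^{\pm2\epsilon_j}\quad\text{on }\{t\in J_n:\psi_n(t)+x_0\in I_a\}.$$
This set consists of at most three intervals, of total length at least $(1-3\epsilon_j)/\lambda_j$. Hence it contains
$$M_j=\lceil(1-4\epsilon_j)/\lambda_j\rceil$$
intervals $[k,k+1]$ with $k\in\Z$ and $2\leq k<g_n(0)-2$. Choose exactly $M_j$ of them for each $a\in A^j$. Call the arcs $\psi_n((k,k+1))$ the {\em good arcs with letter $a$}.

The good arcs have total measure at least $1-6\epsilon_j$. Their closures lie in $U_n$, and $\pi_n$ maps each of them diffeomorphically onto $(0,1)$.

Put $l_{10}=N$ and $l_{j+1}=n_j+1$. Let $d_j$ be the degree of $\pi_{l_j,n_j}$ over $U_{n_j}$. Each good arc has $d_j$ preimages under this map. We thus obtain inverse branches of $\pi_{l_j,l_{j+1}}$,
$$\tau^j_{b,a}:(0,1)\to(0,1),\qquad(b,a)\in B_j\times A^j,\qquad\#B_j=d_jM_j\geq2.$$
Their images are disjoint and have closures in $(0,1)$. The levels from $l_j$ to $n_j-1$ are not special, so Lemma \ref{three} (ii) gives
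\begin{equation}\label{branch}
|(\tau^j_{b,a})'|=\Lambda_j\nu^j(a)e^{\pm\delta_j},\qquad\delta_j=2\epsilon_j+C\sum_{l_j\leq n<n_j}e^{-n}.
\end{equation}
Here $\Lambda_j$ depends only on $j$, and $\delta=\sum\delta_j$ is finite.

For a word $x_{10}\cdots x_j$ with $x_i\in B_i\times A^i$, call the interval $\tau^{10}_{x_{10}}\cdots\tau^j_{x_j}((0,1))$ a {\em cylinder of depth $j$}. Let $\Xi_j$ be the union of these cylinders, and let $\Xi=\bigcap\Xi_j$. Let $\Omega=\prod(B_j\times A^j)$, and let $\mathbb P$ be the product of the uniform measures on the $B_j$ and the $\nu^j$.

\begin{lemma}\label{measure}
The coding by cylinders identifies $\Xi$ with $\Omega$. We have $m(\Xi)>0$, and $m|_\Xi$ is equivalent to $\mathbb P$.
\end{lemma}

\begin{proof}
By (\ref{branch}), a cylinder $\Delta$ of depth $j$ has length $Z_j\mathbb P(\Delta)e^{\pm\delta}$, where $Z_j$ depends only on $j$. Hence $m(\Xi_j)=Z_je^{\pm\delta}$, and the lengths of the cylinders tend to $0$. The closure of each cylinder lies in its predecessor. This proves the first assertion.

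The image of $m$ under $\pi_{l_j,n_j}$ has a density. Up to a factor $e^{\pm\delta}$, it is a constant multiple of the number of preimages. By Lemma \ref{comb} (2) and $m(U_{n_j})\geq1/2$, it is at most $4e^{2\delta}$. So the images of the branches $\tau^j_{b,a}$ cover $(0,1)$ except for a set of measure at most $24e^{2\delta}\epsilon_j$. By (\ref{branch}),
$$m(\Xi_j)\geq(1-24e^{4\delta}\epsilon_j)\,m(\Xi_{j-1}).$$
Each $m(\Xi_j)$ is positive and $\sum\epsilon_j<\infty$, so $m(\Xi)>0$.

It follows that the $Z_j$ lie between two positive constants. Therefore $m(\Delta\cap\Xi)=\lim_im(\Delta\cap\Xi_i)$ is comparable to $\mathbb P(\Delta)$, uniformly in the cylinder $\Delta$.
\end{proof}

\begin{lemma}\label{tail}
Two points of $\Xi$ lie on one $f_N$-orbit if and only if their codes differ in finitely many places.
\end{lemma}

\begin{proof}
The codes of $x$ and $x'$ agree from the index $j$ on exactly when $\pi_{N,l_j}x=\pi_{N,l_j}x'$. By Lemma \ref{comb} (1), the points then lie on one orbit.

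Conversely, let them lie on one orbit. By the same lemma, for all large $n$ we have $\pi_{N,n}x'=f_n^k\pi_{N,n}x$ with $|k|\leq1$. Take $n$ special. Then $\pi_{N,n}x=\psi_n(t)$ lies in a good arc, so $t+k\in J_n$. Hence $\pi_{N,n}x'=\psi_n(t+k)$, and the two points have the same image under $\pi_n$.
\end{proof}

By Lemmas \ref{measure} and \ref{tail}, the orbit relation of $f_N$ restricted to $\Xi$ is the product of the orbit relation of $\OO$ with the tail relation on $\prod B_j$. The second factor is of type ${\rm II}_1$. So $f_N$ has the same associated flow as $\OO$, and it is not of type ${\rm II}_1$. By (K), it is orbit equivalent to $\OO$. This proves Proposition \ref{model}.

\section{The $C^\infty$ topology}

It remains to prove Theorem \ref{smooth}. Its second assertion holds because linearizable diffeomorphisms are of type ${\rm II}_1$.

The space $F^\omega_\alpha$ is $C^\infty$-dense in $F_\alpha$: approximate by an analytic diffeomorphism, and restore the rotation number by a small rotation. By Theorem \ref{main} (1), $\Lin_\alpha$ is $C^\infty$-dense as well, which settles type ${\rm II}_1$. For other $\OO$, the set $F^\omega_\alpha(\OO)$ is invariant under analytic conjugation. So we need only show that $R_\alpha$ is in its $C^\infty$ closure. If $\alpha$ is not Brjuno, this follows from Theorem \ref{main} (2).

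Let $\alpha\in(0,1)$ be a Brjuno number outside $\HH$. One could conclude from Theorem \ref{main} (3) and the unpublished almost reducibility theorem of Avila and Krikorian (see \cite{FK}). We give a direct argument instead. Apply (\ref{sub}) to a non linearizable element of $F^\omega_\alpha$. We get a subcritical pair $(\alpha_0,u)$, with $u$ as large as we please and $\alpha_0$ in the $GL(2,\Z)$-orbit of $\alpha$.

\begin{lemma}\label{slog}
There is $u_0\geq u$ such that $(\alpha_0,u_0)$ is subcritical and
$$u_n/\log(1/\beta_n)\to\infty.$$
\end{lemma}

\begin{proof}
Let $u^*$ be the supremum of the subcritical initial values. It is finite by Lemma \ref{arith} (2). Choose a subcritical $u_0\geq\max(u,u^*-1/4)$. Let $v_n$ and $v'_n$ be the orbits of $u^*+1/4$ and $u^*+1/8$ under the maps $\Phi_n$. By (\ref{phi1}), $v_n-v'_n\to\infty$. Lemma \ref{arith} (1), applied to $v'_n$, gives $v_n>B(\alpha_n)$ for large $n$. Hence $\inf\beta_nv_n>0$.

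Define $\rho=1$ on $[0,1]$ and $\rho(x)=\rho(\log x)/x$ for $x>1$. Let $\Sigma(x)=\int_0^x\rho$, so that $\Sigma(e^x)=\Sigma(x)+1$. By induction, $0\leq-\rho'/\rho\leq\min(1,2/x)$ off a discrete set. Thus $\rho$ is nonincreasing and $x^2\rho(x)$ is nondecreasing.

We claim that for $\Phi=\Phi_{\alpha_n}$ and all $x$ larger than an absolute constant,
\begin{equation}\label{contract}
(\Sigma\circ\Phi)'(x)\leq\Sigma'(x).
\end{equation}
Put $\ell=\ell_n$, $t=x-\ell$ and $\Lambda=\log\Phi(x)=x-k(t)$, where
$$k(t)=t-\log\log(1+e^t),\qquad h(t)=(1+e^{-t})\log(1+e^t).$$
We have $\Phi/\Phi'=h(t)\geq\max(1,t)$, so (\ref{contract}) reads $\rho(\Lambda)\leq h(t)\rho(x)$.

If $t\leq4$, then $k(t)\leq C\log h(t)\leq C$, since both $k$ and $\log h$ are asymptotic to $e^t/2$ at $-\infty$. So
$$\rho(\Lambda)/\rho(x)\leq(x/\Lambda)^2\leq e^{2k(t)/\Lambda}\leq h(t).$$
If $4<t\leq x/2$, then $\Lambda\geq\ell\geq x/2$, and $\rho(\Lambda)/\rho(x)\leq4\leq h(t)$. If $t>x/2$, then $\Lambda\geq\ell+\log(x-\ell)\geq\log x+\ell/2$, whence $t\Lambda\geq x\log x$. Therefore
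$$\rho(\Lambda)=\frac{\rho(\log\Lambda)}\Lambda\leq\frac{\rho(\log\log x)}{\Lambda}=\frac{\rho(x)\,x\log x}\Lambda\leq t\rho(x).$$
This proves (\ref{contract}).

Consequently $\Sigma(v_n)-\Sigma(u_n)\leq1/2$ for all $n$. Let $L_n=\log(1/\beta_n)$. Since $\log v_n\geq L_n-O(1)$, we have $\Sigma(v_n)\geq\Sigma(L_n)+1-o(1)$. Thus $\Sigma(u_n)\geq\Sigma(L_n)+1/2-o(1)$. On the other hand, $\Sigma(AL_n)-\Sigma(L_n)\to0$ for every fixed $A$. The lemma follows.
\end{proof}

By Proposition \ref{model}, there are $g_n\in D(\alpha_n,u_n-c_1)$ orbit equivalent to $\OO$. Call a sequence {\em negligible} if it is $O(\beta_n^A)$ for every $A$. By Lemma \ref{slog} and (\ref{decay}), $\|g_n-R_{\alpha_n}\|_{10}$ is negligible.

For some fixed $c>0$ we have $\Z+\Z\alpha=c\beta_n(\Z+\Z\alpha_n)$. Put $\tau=1/(c\beta_n)$. Then $\tau,\tau\alpha$ is a basis of $\Z+\Z\alpha_n$. Its coefficients with respect to $1,\alpha_n$ are $O(\beta_n^{-2})$, because $a_k+1\leq\alpha_k^{-2}$. The corresponding generators of $\langle g_n,T\rangle$ differ negligibly from $R_\tau$ and $R_{\tau\alpha}$ on $|\Im z|\leq1$. After conjugation by $z\mapsto z/\tau$, they differ negligibly from $T$ and $R_\alpha$ on $|\Im z|\leq1/\tau$.

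Apply Lemma \ref{glue} to the first generator, with $h=\delta=1/(2\tau)$. The second becomes an element of $D(\alpha)$ which is equivalent to $g_n$ and differs negligibly from $R_\alpha$ on $|\Im z|\leq1/(4\tau)$. By Cauchy's estimates, these elements of $F^\omega_\alpha(\OO)$ converge to $R_\alpha$ in the $C^\infty$ topology. This completes the proof of Theorem \ref{smooth}.

\end{document}
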